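\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Arc-presentations of links.\\
Complete decomposition in polynomially many moves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\w}{\mathbf w}

\begin{document}
\maketitle

\begin{abstract}
I.\,Dynnikov proved that a rectangular diagram of any link can be decomposed
into trivial and prime non-split diagrams by elementary moves that never
increase its complexity $n$. We prove that $O(n^8\log n)$ such moves suffice,
with a constant independent of the link. A single factorization, splitting,
or untangling takes $O(n^7\log n)$ moves. We deduce polynomial bounds for
exhibiting a connected sum by Reidemeister moves and for the Birman--Menasco
theorems on closed braids.
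\end{abstract}

\tableofcontents

\section*{Introduction}

The \emph{decomposition problem} asks one to express a given link, by means of
distant unions and connected sums, through unknots and prime non-split links.
It was solved by W.\,Haken~\cite{H} and H.\,Schubert~\cite{S}.
I.\,Dynnikov~\cite{D}, building on work of J.\,Birman and
W.\,Menasco~\cite{BM4,BM5} and of P.\,Cromwell~\cite{C}, found a solution
that can be explained in a few lines.

A \emph{rectangular diagram} is a link diagram made of horizontal and vertical
edges, no two on a line, with the vertical edge on top at every crossing. Its
\emph{complexity} $n$ is the number of vertical edges. The \emph{elementary
moves} are cyclic permutations of parallel edges, exchanges of neighbouring
parallel edges whose ends do not interleave, destabilizations, which lower $n$
by one, and stabilizations, which raise it. Theorem~1 of~\cite{D} says that
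the first three kinds of moves suffice to make any diagram \emph{completely
decomposed}, that is, assembled by distant unions and connected sums from
trivial diagrams and diagrams of prime non-split links. The theorem does not
say how long this \emph{monotonic simplification} has to be. Counting
diagrams gives a bound of about $n^{2n}$.

M.\,Lackenby~\cite{L1} obtained a polynomial bound for one of the three parts
of the problem: a diagram of a split link can be split monotonically in
$O(n^{10})$ moves. He obtained a bound of the same order for the unknot, but
that sequence of moves contains stabilizations. His theorems do not cover
composite links. In~\cite{L2} he bounds the number of Reidemeister moves
between two diagrams of a link by a polynomial that depends on the link, with
no claim of monotonicity. Other extensions of~\cite{D}, such
as~\cite{DP1,HK}, determine which diagrams can be simplified, and~\cite{K}
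shows that a satellite structure need not become visible.

We prove that the whole of Dynnikov's theorem holds with a polynomial bound.

\begin{theorem}\label{main}
There is a constant $C$ with the following property. Let $D$ be a rectangular
diagram of complexity $n$ of an arbitrary link, and let $k\leqslant n$ be the
number of unknots and prime non-split links in its decomposition. Then $D$ can
be made completely decomposed by at most
$$Ck\,n^7\log n$$
cyclic permutations, exchanges, and destabilizations.
\end{theorem}

We have no reason to think that the exponent is optimal. Nor does the proof
find the moves in polynomial time, since it uses spheres of least weight.

The strategy is that of~\cite{L1}: one generalized exchange simplifies many
parallel sheets of a normal surface, and a large flat region is impossible
because it would produce a torus. We carry it out for the rectangular surfaces
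of Dynnikov and Prasolov~\cite{DP2,DP3}. The main tool is
Lemma~\ref{parallel}, by which the regions where a least weight sphere is
parallel to itself are simply connected. It is modelled on the study of
exchange annuli by Jaco and Tollefson~\cite{JT}, and it holds for factorizing
spheres as well as for splitting ones. It gives a short proof that flat
regions are small, and a better estimate of what one move gains. The unknot is
reduced to the split case by doubling, which is why no stabilizations are
needed.

\section{Preliminaries}

All constants implied by $O(\cdot)$ are absolute. Statements of~\cite{D} are
numbered as in its arXiv version.

\subsection{Diagrams and shuffles}

Write $S^3=S^1_\varphi*S^1_\theta$ and call these two circles the \emph{axes}.
A point $(s,t)$ of the torus $S^1_\varphi\times S^1_\theta$ determines a
segment $s*t$ joining them. We identify a diagram $D$ with the set of its
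\emph{corners} in the torus. The vertical and horizontal circles through the
corners are its \emph{columns} and \emph{rows}. The link is
$L=\bigcup_{(s,t)\in D}s*t$, and it cuts the axes into $2n$ \emph{gaps}.
Whatever we say about columns applies to rows by symmetry.

To \emph{shuffle} the columns means to cut $S^1_\varphi$ at a point and
permute them by exchanges that avoid the cut, no pair being exchanged twice.
In the plane, a shuffle consists of at most $n$ cyclic permutations and
$n^2/2$ exchanges. The decompositions in~\cite[Proposition~5]{D} express a
generalized exchange move by three shuffles. They also show that two
neighbouring columns joined by a row can be \emph{merged}, in a knot diagram
with $n>2$, by a shuffle and a destabilization.

\subsection{Rectangular surfaces}

A \emph{rectangle} is a product $r=[s,s']\times[t,t']$ of two proper arcs. We
call its vertices \emph{marks}. Consider a finite collection $\Pi$ of
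rectangles such that

\medskip\noindent
(R)\quad a mark of a rectangle lies in at most one other rectangle; if it
does, it is a mark of both, and the two occupy opposite quadrants at it.

\medskip\noindent
We recall the surface $\widehat\Pi\subset S^3$ of~\cite{DP2}. Each rectangle
$r$ gives a \emph{tile} $\widehat r$, a disk bounded by the four segments
corresponding to its marks. The tile meets each page $\theta=\mathrm{const}$,
$\theta\in(t,t')$, in one arc from $s$ to $s'$, and symmetrically for
$\varphi$. Its interior misses the axes, and it crosses $x*y$ once if $(x,y)$
is interior to $r$ and not at all otherwise. The tiles have disjoint interiors,
and $\widehat\Pi$ is their union. It will always be a sphere or a disk.

We call the vertices of the tiling \emph{nodes} and its edges \emph{ribs}.
The \emph{valence} $d(v)$ of a node is the number of tiles at it. It is even
for an interior node, because the rectangles lie alternately on the two sides
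of the corresponding circle. A sphere has two more nodes than tiles, and
$\sum(4-d(v))=8$. For a tiled disk,
\begin{equation}\label{euler}
\sum_{v\text{ interior}}(4-d(v))+\sum_{v\text{ on the boundary}}(2-d(v))=4.
\end{equation}
If $\widehat\Pi$ is a disk, the marks that belong to only one rectangle form a
diagram $\partial\Pi$ of its boundary.

\subsection{Wrinkles}

Suppose that $\Pi$ has more than two rectangles. A \emph{wrinkle} is an
interior node $s_1$ of valence two, say on $S^1_\varphi$. Its rectangles are
$$r_1=[s_2,s_1]\times[t_1,t_2],\qquad r_2=[s_1,s_3]\times[t_2,t_1].$$
By (R), the three points $s_i$ cut the circle into the intervals
$A=(s_2,s_1)$, $B=(s_1,s_3)$, $C=(s_3,s_2)$. To \emph{remove} the wrinkle,
delete $r_1,r_2$ and reorder the circle by the rule
$$s_2\,A\,s_1\,B\,s_3\,C\ \longmapsto\ B\,s\,A\,C,$$
where both $s_2$ and $s_3$ go to $s$. This is the wrinkle reduction
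of~\cite{DP3}.

\begin{lemma}\label{wrinkle}
The new collection $\Pi'$ satisfies {\rm(R)}. Its tiling is obtained by
deleting the two tiles and identifying the rib $s_2*t_i$ with $s_3*t_i$,
$i=1,2$.

Let $\widehat\Pi$ be a sphere with no node on $L$, and let $r_1\cup r_2$
contain no corner of $D$. Then the reordering is a shuffle $L\mapsto L'$, and
the triples $(S^3,L,\widehat\Pi)$ and $(S^3,L',\widehat{\Pi'})$ are
homeomorphic.
\end{lemma}

\begin{proof}
A rectangle having $t_1$ or $t_2$ in the interior of its vertical extent lies
over one of $A,B,C$ by (R), so it moves rigidly together with everything over
that interval. Each other remaining rectangle lies in one of the bands
$[t_2,t_1]$, $[t_1,t_2]$. In the first band all marks other than those of
$r_1,r_2$ lie over $C\cup\{s_2\}\cup A$, and in the second they lie over
$B\cup\{s_3\}\cup C$. Each of these sets keeps its cyclic order. Finally, the
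rectangles that come to meet at $(s,t_i)$ occupy opposite quadrants. This
proves the first part.

The columns of $D$ in $A$ have their corners in $(t_2,t_1)$ and those in $B$
have theirs in $(t_1,t_2)$, so the two groups can be exchanged. In the pages
of $(t_1,t_2)$ an arc of the sphere joins $s_1$ to $s_2$, and in those of
$(t_2,t_1)$ an arc joins it to $s_3$. These arcs miss $L$. After a suitable
perturbation of the multiple saddles, $s_1$ is a good two-valent vertex in the
sense of~\cite{D}. Its elimination \cite[Lemma~3 and Case~3 of Lemma~6]{D}
preserves the topological type of the triple and produces exactly the page
sections of $(L',\widehat{\Pi'})$.
\end{proof}

\subsection{Two triangulations}

We use two triangulations of $S^3$ that contain $L$ and the axes in the
1-skeleton. The first is economical. The halving argument behind it is
familiar from sorting and from estimates of flip distance~\cite{STT}.

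\begin{lemma}\label{small}
There is such a triangulation with $O(n\log n)$ tetrahedra.
\end{lemma}

\begin{proof}
The sphere $S^3$ is the torus times an interval, with vertical circles
collapsed at one end and horizontal circles at the other. The link is the
image of $D$ times the interval. Cut the torus into a square, and let
$h=\lceil\log_2n\rceil$. For $0\leqslant i\leqslant h$, divide the square into
vertical strips by halving the set of columns $i$ times, and cut each strip
along the horizontal segments through the corners lying in it. This gives a
subdivision $\mathcal C_i$ with $O(n)$ cells, in which we make the corners
vertices. Every horizontal segment of $\mathcal C_{i+1}$ lies in one of
$\mathcal C_i$, and the latter crosses at most one new vertical line. So the
common refinement of $\mathcal C_i$ and $\mathcal C_{i+1}$ has $O(n)$ cells.

Stack the products of $\mathcal C_0,\dots,\mathcal C_h$ with intervals, using
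these refinements where two layers meet. Horizontal circles containing all
the vertices cut $\mathcal C_0$ into $O(n)$ annuli. Hence it can be divided
into $O(n)$ triangles on which the projection to $S^1_\theta$ is simplicial.
The same holds for $\mathcal C_h$ and $S^1_\varphi$ once the columns are
added. Attach the two mapping cylinders and subdivide barycentrically twice.
\end{proof}

The second triangulation, $T(D)$, was proposed in~\cite{D} and used
in~\cite{L1}. Its $n^2$ tetrahedra are the joins $I*J$ of gaps. We use it only
for $n\geqslant3$, when it is simplicial.

\begin{lemma}\label{normal}
A normal sphere $S$ in $T(D)$ that meets the axes in more than two points is
normally isotopic to a rectangular sphere $\widehat\Pi$. Each rectangle of
$\Pi$ is crossed by a column and a row of $D$. The ribs correspond to the
normal quadrilaterals that meet both axes.
\end{lemma}

\begin{proof}
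Cut each quadrilateral meeting both axes along the diagonal that joins them.
To each resulting piece of $S$ in $I*J$ assign a \emph{shadow} in $I\times J$.
In the following table $s,t$ are ends of $I,J$, the points $x\in I$, $y\in J$
are the vertices of the piece on the axes, and intervals are taken inside
$I,J$.
\begin{center}
\begin{tabular}{ll}
quadrilateral missing the axes & $I\times J$\\
triangle cutting off $s$ & $[s,x]\times J$\\
triangle cutting off $t$ & $I\times[t,y]$\\
half-quadrilateral with a vertex on $s*t$ & $[s,x]\times[t,y]$
\end{tabular}
\end{center}
Glue the shadows as the pieces are glued along normal arcs. The result is a
surface immersed in the torus, with straight sides and convex right angles. By
the Gauss--Bonnet formula each component is a rectangle, an annulus, or a
torus. In the last two cases it accounts for all of $S$, which then meets the
axes at most twice. So all components are rectangles. They lie alternately on
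the two sides of the circle of a node, so their sides are proper arcs.

A quadrilateral through $x,y$ gives a mark $(x,y)$, with the shadows of its
halves in opposite quadrants. The other disks in its tetrahedron are triangles
and parallel quadrilaterals, whose shadows miss $(x,y)$. This is (R). Every
shadow contains a vertex of $I\times J$. Lastly, the tiles meet each
tetrahedron in pieces with the same shadows as those of $S$.
\end{proof}

\section{Proof of the main result}

Call $D$ \emph{split} if its columns can be divided into two non-empty cyclic
intervals joined by no row. Call it \emph{composite} if they can be divided
into two intervals joined by exactly two rows, with both of the resulting
connected summands non-trivial. Theorem~\ref{main} will be derived from three
statements.

\begin{prop}\label{comp}
A diagram of a non-split composite link can be made composite by
$O(n^5\log n)$ shuffles.
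\end{prop}

\begin{prop}\label{split}
A diagram of a split link can be made split by $O(n^5\log n)$ shuffles.
\end{prop}

\begin{prop}\label{triv}
A diagram of the unknot can be made trivial by $O(n^5\log n)$ shuffles and
destabilizations.
\end{prop}

The three proofs have the following steps in common.
\begin{enumerate}
\item We take a factorizing or splitting sphere meeting the axes in the least
number $W$ of points, and show that $\log W=O(n\log n)$.
\item We show that its tiling contains no square grid of size more than
$O(n^2)$.
\item We deduce that it has $m$ parallel wrinkles, where $W=O(mn^4)$.
\item One shuffle removes them all. We repeat this until $W=O(n^4)$, and then
we can afford to simplify one node at a time.
\end{enumerate}

\subsection{Minimal spheres}

Let $L$ be split, or non-split and composite. A \emph{characteristic sphere}
is a splitting sphere in the first case. In the second, it is a sphere meeting
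$L$ in two points with a non-trivial tangle on each side.

Some gaps may be declared \emph{narrow}. There will be none except
in~\ref{unknot}. Let $T$ be a triangulation with $L$ and the axes in its
1-skeleton, and let $e_1,e_2,\dots$ be its edges. For a surface $F$ in general
position put
$$\w(F)=\bigl(N(F),\,W(F),\,|F\cap e_1|,\,|F\cap e_2|,\dots\bigr),$$
where $N$ counts points on narrow gaps and $W$ counts all points on the axes.
Order these vectors lexicographically, and take a characteristic sphere $S$
with least $\w(S)$. The pair $(N(S),W(S))$ does not depend on $T$.

The usual normalization makes $S$ normal without raising any $|S\cap e_i|$.
Two things need checking for a factorizing sphere. First, a compressing disk
disjoint from $L$ cannot be bounded by a meridian, so the compression cuts off
a sphere disjoint from $L$, which bounds a ball in $S^3\setminus L$. Second,
no edge compression occurs along $L$, since it would make one of the tangles
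trivial. We call the normal sphere so obtained \emph{minimal}.

The cells of $S$ are its points on edges, its normal arcs, and its normal
disks. Cells of one type form a linearly ordered \emph{stack}. Let $V$ be one
of the two balls bounded by $S$, and coorient $S$ towards $V$. Let
$U_j\subset S$ be the subcomplex of cells that are followed by at least $j$
cells of their stack in the direction of the coorientation. Passing to the
$j$-th of them is a cellular embedding $\sigma_j\colon U_j\to S$. The
coorientations alternate along a stack. Hence $\sigma_1$ is a free involution
of $U_1$, whereas $\sigma_2$ preserves orientation and can be iterated only
finitely often on any cell.

\begin{lemma}\label{parallel}
Let $S$ be minimal and $j\geqslant1$. Every simple closed curve in $U_j$
bounds a disk in $U_j$. A disk in $U_j$ contains at most half of the points of
$S$ on any edge of $T$.
\end{lemma}

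\begin{proof}
We first show that the components of $G=U_1/\sigma_1$ are simply connected.
Over a simple closed edge path $\gamma$ of $G$ lies a band $E$, contained in
the 2-skeleton of $T$ and properly embedded in $V$. Since $V$ is a ball, $E$ is
an annulus. Its boundary cuts $S$ into disks $\Delta_1,\Delta_2$ and an annulus
$F$, and $\Delta_1\cup E\cup\Delta_2$ bounds a ball $Z\subset V$.

Push $E$ slightly into $Z$, off the 1-skeleton, so that the vertices on
$\partial E$ pass to $F$. The sphere $P=\partial Z$ now has
$\w(P)=\w(\Delta_1)+\w(\Delta_2)<\w(S)$, so it is not characteristic. We claim
that $Z\cap L$ is empty or is an unknotted arc from $\Delta_1$ to $\Delta_2$.

If $P$ misses $L$, then one side of $P$ misses $L$. This side is $Z$, since
the other one contains $S^3\setminus V$. Suppose that $P$ meets $L$. The two
components of $\partial E$ are homologous in $S^3\setminus L$, so both are
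meridians or neither is. Thus the two points of $S\cap L$ lie in one
$\Delta_i$, or one in each. If both lie in $\Delta_1$, say, then $P$ is
obtained from $S$ by replacing the disk $F\cup\Delta_2$ with
$E\cup\Delta_2$. As $L$ is non-split, $P$ would be characteristic. So there is
one point in each $\Delta_i$, and the tangle on one side of $P$ is trivial. The
tangle outside $Z$ has the non-trivial tangle outside $V$ as a summand, so the
trivial one is in $Z$. The claim follows.

By the claim, moving $\Delta_1$ across $Z$ gives another characteristic sphere
$S'$, in which $\Delta_1$ is replaced by $E$ and a parallel copy of
$\Delta_2$. Hence $\w(\Delta_2)\geqslant\w(\Delta_1)$, and by symmetry the two
are equal. In particular, $P$ meets every edge in an even number of points, so
all vertices of $T$ lie on one side of it.

Return $E$ to the 2-skeleton. The disks $\Delta_1,\Delta_2$ leave $E$ on the
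same side, so $S'$ is normal. It has the same edge weights as $S$, hence the
same normal coordinates. Therefore $\Delta_1\cup\Delta_2$ contains an even
number of disks from each stack. Now $S$ cuts the tetrahedra into
\emph{slabs} between parallel disks and other regions. A path in a tetrahedron
enters or leaves $Z$ exactly when it crosses $\Delta_1\cup\Delta_2$, and any
region that is not a slab is reached from a vertex by crossing whole stacks.
So these regions are all inside $Z$ or all outside. They cannot all be inside,
for then the ball complementary to $V$ would consist of slabs and be an
interval bundle over a closed surface. Thus $Z$ consists of slabs,
$\Delta_1\subset U_1$, and $\gamma$ is null-homotopic in $G$.

It follows that each component of $U_1$ is simply connected and disjoint from
its image under $\sigma_1$. This proves the lemma for $j=1$ and either
coorientation. It also proves the second assertion for all $j$, since
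$U_j\subset U_1$.

For the first assertion it suffices to consider edge paths, and we use
induction. Let $\gamma\subset U_{j+1}$ be a simple closed edge path, bounding
a disk $\Delta\subset U_j$. The disk $\sigma_j(\Delta)$ has a parallel
neighbour on the side it came from. The curve $\sigma_j(\gamma)$ has one on the
other side, and so it bounds a disk $\Delta'$ that has one too. The disks
$\sigma_j(\Delta)$ and $\Delta'$ share a point on some edge of $T$, and each
contains at most half of the points on that edge. So they are not
complementary, and hence they coincide. Thus $\Delta\subset U_{j+1}$.
\end{proof}

Give $S$ either its normal cell structure or, for $T=T(D)$, the tiling of
Lemma~\ref{normal}. Let $U$ be the union of the cells contained in $U_2$. Let
$\rho\colon S\to X$ be the quotient map identifying each of them with its
image under $\sigma_2$. The 2-cells of $X$ inherit their orientation from $S$.

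\begin{lemma}\label{homology}
The group $H_2(X;\Z)$ is generated by $\rho_*[S]$. Moreover,
$\log W(S)=O(n\log n)$.
\end{lemma}

\begin{proof}
The orbits of $\sigma_2$ on cells are finite chains, so the sequence
$$0\longrightarrow C_*(U)\stackrel{1-\sigma_2}{\longrightarrow}C_*(S)
\longrightarrow C_*(X)\longrightarrow0$$
is exact. Since $H_1(U)=0$ by Lemma~\ref{parallel}, $H_2(S)$ maps onto
$H_2(X)$.

Apply this to the normal cells in the triangulation of Lemma~\ref{small}. The
boundary matrix $C_2(X)\to C_1(X)$ has $O(n\log n)$ columns, each of Euclidean
length at most $2$. Its kernel is generated by $\rho_*[S]$, whose entries are
positive and add up to the number of normal disks. By Cramer's rule and
Hadamard's inequality, as in~\cite{HLP}, they are at most $2^{O(n\log n)}$.
\end{proof}

\subsection{A pattern that is never present}

From now on $S$ is minimal in $T(D)$. Until Lemma~\ref{descent} we assume
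$W(S)>4$. We regard each tile as a unit square, and $\sigma_j$ as an isometry
on it.

The complement of an open tile contains all the nodes. So, by
Lemma~\ref{parallel}, a tile lies in $U_j$ as soon as its four ribs do. A rib
outside $U_j$ is among the first or last $j$ in one of at most $n^2$ stacks.
Hence
\begin{equation}\label{few}
\text{at most $2jn^2$ ribs and $4jn^2$ tiles are not contained in $U_j$.}
\end{equation}

A \emph{grid of size $a$} is a cellular embedding of $[0,a]^2$, divided into
unit squares, in the tiling. The next lemma is the counterpart of the bound on
Euclidean regions in~\cite{L1}.

\begin{lemma}\label{flat}
There is no grid of size $\ell=2\cdot10^5n^2$.
\end{lemma}

\begin{proof}
Put $a=\ell/2$ and $b=a/20$. Suppose that there is a grid of size $2a$, and use
its coordinates.

\smallskip\noindent{\it A period.}
Consider the subgrids $z+[0,a]^2$ with $z\in\{0,\dots,b\}^2$. The disk
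complementary to a grid of size $a$ contains more than half of the nodes. By
Lemma~\ref{parallel}, such a grid lies in $U_2$ whenever its boundary does.
Apply $\sigma_2$ to each subgrid as many times as possible. The final grid has
a boundary rib outside $U_2$. It is determined by this rib, its position in
$\partial[0,a]^2$, its direction, and the side on which the grid lies.
By~\eqref{few} there are at most $64an^2<(b+1)^2$ possibilities. So two
subgrids give the same final grid. Thus there are a square $Q$ of side $a$ and
a vector $v\in\Z^2$ with $0<|v|_\infty\leqslant b$ such that
\begin{equation}\label{period}
\rho(z+v)=\rho(z)\qquad\text{for all }z\in Q.
\end{equation}

\smallskip\noindent{\it Two lines with the same image.}
Let $v_0$ be the primitive vector in the direction of $v$, and let
$h=|v_0|_\infty$. The lines $\det(v_0,z)\in\Z+\frac12$ miss the nodes. They
meet all unit squares in the same pattern of at most $2h$ chords. At least
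$ah/4$ of them meet the square of side $a/3$ concentric with $Q$. On each of
these choose a point $z$ of that square, and take the shortest segment that
consists of whole chords and contains $[z-v,z+v]$. It lies in $Q$.

Apply $\sigma_2$ to the tiles met by the segment until one of them is not in
$U_2$. Record this tile, its identification with the unit square, and the
chord. From the midpoint of the chord the segment continues for at least the
length of $v$ either forwards or backwards; record which. These data determine
a directed straight segment in $S$ of the length of $v$. There are at most
$$8n^2\cdot8\cdot2h\cdot2<ah/4$$
possible records, so two lines have the same one. Hence there are points
$z_1,z_2$ on different lines such that the segments $[z_i,z_i+v]$ lie in $Q$
and
\begin{equation}\label{second}
\rho(z_1+uv)=\rho(z_2+uv)\qquad\text{for }0\leqslant u\leqslant1.
\end{equation}

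\smallskip
By~\eqref{period} and~\eqref{second}, $\rho$ identifies the opposite sides of
the parallelogram with vertices $z_1,z_2,z_2+v,z_1+v$. This gives a map of a
torus to $X$. Consider the cocycle equal to $1$ on every square of $X$. Its
value on the torus is the area of the parallelogram, which is positive and
smaller than its value on $\rho_*[S]$. This contradicts Lemma~\ref{homology}.
\end{proof}

\subsection{A pattern that is always present}

Two wrinkles have the same \emph{type} if their points $s_1,s_2,s_3,t_1,t_2$
lie in the same respective gaps. Let $m$ be the largest number of wrinkles of
$S$ of one type. Since $\sum(4-d(v))=8$, we have $m\geqslant1$.

\begin{lemma}\label{thick}
$W(S)=O(mn^4)$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the union of the tiles contained in $U_m$. No wrinkle is interior
to $Y_0$, since its images under $\sigma_1,\dots,\sigma_m$ would be $m$ more
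wrinkles of its type. So all interior nodes of $Y_0$ have valence at least
four. Let $Y_{i+1}$ be the union of the tiles whose nodes are all interior to
$Y_i$. By Lemma~\ref{parallel}, $Y_0\neq S$ and every simple closed curve in
$Y_0$ bounds a disk in $Y_0$. The latter property passes to each $Y_i$. It
follows that the classes of tiles of $Y_i$ connected through ribs are disks.

Let $|Y_i|$ be the number of tiles of $Y_i$, let $p_i$ be the number of its
boundary ribs, and let $\nu_i$ be the sum of $d(v)-4$ over its interior nodes.
We claim that
\begin{equation}\label{peel}
|Y_i|-|Y_{i+1}|\leqslant2p_i,\qquad p_{i+1}\leqslant p_i-2\nu_i.
\end{equation}
It suffices to treat one disk, with numbers $p$ and $\nu$. For a tile of this
disk let $\beta$ and $\epsilon$ count its nodes and ribs on the boundary.
By~\eqref{euler}, $\sum\beta=2p-4-\nu$, which gives the first inequality.

For the second, deleting a tile with $\epsilon=3$ lowers $p$ and does not
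change the interior nodes, and the case of a single tile is clear. So assume
$\epsilon\leqslant2$ throughout. A boundary rib of $Y_{i+1}$ has both ends
interior to the disk and belongs to a tile with $\beta\geqslant1$. Such a tile
has two ribs with interior ends if $\beta=1$, at most one if $\beta=2$, and
none otherwise. In each case the number is at most $2\beta-3\epsilon$. The sum
of these bounds is $p-8-2\nu$, which proves~\eqref{peel}.

The sequence $\nu_i$ is non-negative and non-increasing. So~\eqref{peel} gives
$$|Y_0|-|Y_{3\ell}|\leqslant6\ell p_0,\qquad\nu_\ell\leqslant p_0/(2\ell).$$

It remains to count the tiles of $Y_{3\ell}$. Take one as the corner square of
a grid. As long as all nodes of the grid have valence four, enlarge it by a row
and a column. Up to size $\ell$ it stays in $Y_{\ell+1}$. It also stays
embedded, because the disks of $Y_0$ are CAT(0) and the square is mapped by a
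local isometry \cite[II.4.14 and II.5]{BH}. By Lemma~\ref{flat} the process
stops before size $\ell$, on meeting a node $v$ interior to $Y_\ell$ with
$d(v)\geqslant6$. The initial tile is recovered from a tile at $v$ and the
position of that tile in the grid. This leaves $O(d(v)\ell^2)$ possibilities
for each $v$. As $d(v)\leqslant3(d(v)-4)$, we obtain
$|Y_{3\ell}|=O(\ell^2\nu_\ell)=O(\ell p_0)$.

By~\eqref{few}, at most $4mn^2$ tiles lie outside $Y_0$, so
$p_0\leqslant16mn^2$. Thus $S$ has $O(\ell mn^2)=O(mn^4)$ tiles.
\end{proof}

\subsection{Simplifying the sphere}

\begin{lemma}\label{descent}
After $O(n^5\log n)$ shuffles the minimal sphere has $W=O(n^4)$. These
shuffles keep the two ends of each narrow gap together and do not increase $N$,
provided that initially the minimal sphere meets each narrow gap once and no
characteristic sphere misses one.
\end{lemma}

The proviso is vacuous if there are no narrow gaps. When there are, we always
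assume it, with the ends of each narrow gap lying on the two different
components of a two-component link. It then persists under the shuffles.

\begin{proof}
If $m\leqslant2$, we are done by Lemma~\ref{thick}. Otherwise take
$m\geqslant3$ wrinkles of one type, say on $S^1_\varphi$. Their rectangles
contain no corner of $D$, for $S$ would then meet $L$ at least three times.
Likewise none of their nodes $s_i$ lies in a narrow gap.

By Lemma~\ref{normal}, the intervals $A$ and $B$ contain columns of $D$. So
does $C$: otherwise removing a wrinkle would lower $W$ without changing the
cyclic order of the columns, contrary to minimality. Thus $s_2,s_1,s_3$ lie in
three different gaps.

Let $s_1$ be the first of the $m$ wrinkles in its gap, and let $s_1'$ be any
other. Write $[A]$, $[B]$ for the groups of columns of $D$ in $A$, $B$. By (R)
the order on the circle is as on the left below, and removing $s_1$ gives the
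order on the right:
$$s_2'\,s_2\,[A]\,s_1\,s_1'\,[B]\,s_3'\,s_3\ \longmapsto\
s_2'\,s_1'\,[B]\,s_3'\,s\,[A].$$
Now $s_1'$ is still a wrinkle, and no column of $D$ lies between $s_2'$ and
$s_1'$. Removing the remaining wrinkles from first to last therefore makes no
further change in the order of the columns. By Lemma~\ref{wrinkle}, one
shuffle has produced a characteristic sphere with the same $N$ and with $2m$
fewer nodes.

Choose a minimal sphere for the new diagram and repeat. By Lemma~\ref{thick},
each step multiplies $W$ by at most $1-c/n^4$, for an absolute $c>0$.
Lemma~\ref{homology} now bounds the number of steps.
\end{proof}

\begin{proof}[Proof of Propositions \ref{comp} and \ref{split}]
After Lemma~\ref{descent} we finish by the original procedure,
\cite[Lemma~6, Cases 1, 3, 4, 5]{D}. It starts from a characteristic sphere in
general position and removes closed fibres without moving the link. If the
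sphere still meets $S^1_\varphi$ more than twice, it lowers the number of
intersections. To do so it uses at most two generalized exchanges and at most
two reorderings of the rows inside an interval of pages, that is, $O(1)$
shuffles. When only two intersections remain, they divide the columns into the
required intervals. This takes $O(n^4)$ more shuffles.
\end{proof}

\subsection{The unknot}\label{unknot}

\begin{lemma}\label{disk}
If $\widehat\Pi$ is a disk with $f$ tiles, then $\partial\Pi$ can be made
trivial by $O(f)$ shuffles and destabilizations.
\end{lemma}

\begin{proof}
Assume that $\partial\Pi$ is not trivial. We lower $f$ using $O(1)$ shuffles
and at most one destabilization. A node $s_1$ contributing positively
to~\eqref{euler} is of one of two kinds.

\smallskip\noindent{\it Case\/} 1: $s_1$ is a boundary node with a single
rectangle $r$. Let $s_2$ be the opposite node of $r$, and $t_1,t_2$ the other
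two. By (R), one shuffle slides the column $s_1$ of $\partial\Pi$ across $r$ up
to $s_2$. If $s_2$ is interior, the result is the boundary of the disk
$\Pi\setminus\{r\}$. If one of the ribs $s_2*t_i$ is on the boundary, the same
is true after the columns $s_1,s_2$ are merged. In the remaining case both ribs
are interior and have their ends on the boundary. We then call $s_1$
\emph{bad}.

\smallskip\noindent{\it Case\/} 2: $s_1$ is a wrinkle. Its removal moves the
columns of $\partial\Pi$ in $B$ past those in $\{s_2\}\cup A$, and those in $A$
past $s_3$. By (R) this is a shuffle. If $s_2$ or $s_3$ is interior, the
removal leaves a disk bounded by the shuffled diagram. If one of the paths
$s_2t_is_3$ lies in the boundary, the same is true after the columns $s_2,s_3$
are merged. In the remaining case we call $s_1$ \emph{bad}.

\smallskip
We must find a node of one of these kinds that is not bad. A \emph{cut} is a
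path of one or two ribs that meets the boundary exactly in its two ends. In
both cases, the boundary of the union of the tiles at a bad node contains two
cuts, and these cut off two subdisks with no common tile and no tile at that
node. So if there is no cut, \eqref{euler} provides the node we need.

Otherwise let $\Delta$ be a subdisk with the fewest tiles among those cut off
by a cut. The nodes of that cut contribute at most $3$ to~\eqref{euler} for
$\Delta$. Hence another node $s_1$ of $\Delta$ contributes positively, and all
its tiles lie in $\Delta$. Suppose it is bad. The complement of $\Delta$ is
connected and misses those tiles, so it meets at most one of the two subdisks
just described. The other is a proper part of $\Delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{triv}]
Shift every column and row of $D$ slightly, each to a side of our choice. This
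gives a diagram $D'$ of a parallel copy $L'$ of $L$. Changing one choice
changes the linking number of $L$ and $L'$ by at most one. Two of the uniform
choices give the upper and lower writhes of $D$, which for the unknot are
positive and negative respectively \cite[Corollary~2]{D}. So we can make the
linking number zero.

Declare the $2n$ gaps between corresponding vertices of $L$ and $L'$ narrow.
They lie in the annulus swept out by the shift. Since the linking number
vanishes, $L$ bounds a disk meeting this annulus only in $L$. The boundary of a
thin neighbourhood of the disk splits $L\cup L'$ and meets every narrow gap
once. Every splitting sphere meets every narrow gap, so a minimal one meets
each exactly once.

Apply Lemma~\ref{descent} to $D\cup D'$. Its shuffles restrict to shuffles of
$D$, and $D'$ remains a shifted copy of $D$. We arrive at a minimal sphere $S$
with $O(n^4)$ tiles and one node in each narrow gap.

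Each corner of $D$ determines a tetrahedron $I*J$ with $I,J$ narrow. Two of its
opposite edges lie in $L$ and $L'$, so the only normal disks of $S$ in it are
quadrilaterals meeting both axes. Thus the nodes in $I$ and $J$ are joined by a
rib. These ribs form a simple closed curve on $S$, and their marks form a
diagram combinatorially equivalent to $D$. Apply Lemma~\ref{disk} to a disk of
$S$ bounded by this curve.
\end{proof}

\subsection{Complete decomposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D$ be split or composite, with intervals of columns $I_1,I_2$. A row with
both corners over $I_1$ can be exchanged with any row with both corners over
$I_2$. One shuffle gathers these two kinds of rows into intervals $J_1,J_2$; in
the composite case we gather each kind around one of the two joining rows. All
corners then lie in $I_1\times J_1$ and $I_2\times J_2$, except, in the
composite case, for one in $I_1\times J_2$ and one in $I_2\times J_1$. The
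diagram $D_1$ of the first part is obtained by deleting $I_2$ and $J_2$ in the
split case, and by collapsing each to a point in the composite case. The
diagram $D_2$ is obtained likewise.

Any shuffle of $D_1$ extends to one shuffle of $D$. Indeed, move $I_2$, or
$J_2$, as a whole in place of the point to which it collapses. In the split
case, move it together with a neighbouring column or row. This preserves the
block form and does not change $D_2$. Destabilizations are needed only in split
unknotted parts, and they extend after $O(1)$ shuffles that move the other
block out of the way.

Now apply Proposition~\ref{split} until all parts are non-split. Then apply
Proposition~\ref{triv} to the unknots, and Proposition~\ref{comp} to the other
parts until all are prime. There are fewer than $2k$ applications, each to a
diagram of complexity at most $n$. Altogether we use $O(kn^5\log n)$ shuffles
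of $D$, each consisting of $O(n^2)$ elementary moves.
\end{proof}

\section{Applications}

\subsection{Reidemeister moves}

\begin{coro}
A connected diagram with $c\geqslant2$ crossings of a non-split composite link
can be turned into a connected sum of diagrams of non-trivial links by
$O(c^8\log c)$ Reidemeister moves. The same bound holds for disconnecting a
diagram of a split link and for untangling a diagram of the unknot.
\end{coro}

\begin{proof}
By \cite[Lemmas 2.1--2.3]{L1}, the diagram is isotopic to a rectangular one of
complexity $n\leqslant81c/20$, an exchange costs at most $n$ Reidemeister
moves, and a cyclic permutation costs at most $n^2$. A destabilization costs
$O(1)$. So a shuffle costs $O(n^3)$, and
Propositions~\ref{comp}--\ref{triv} apply.
\end{proof}

For the last two problems the bound in~\cite{L1} is $O(c^{11})$.

\subsection{Closed braids}

The theorems of~\cite{BM4,BM5} acquire the following quantitative form.

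\begin{coro}
Let a braid be given by a word whose length and number of strands add up to
$n\geqslant2$. If its closure is a split or a non-split composite link, it can
be made a split or a composite braid, respectively, by conjugations and
$O(n^7\log n)$ exchange moves. If its closure is the unknot, it can be reduced
to one strand by conjugations, destabilizations, and $O(n^7\log n)$ exchange
moves.
\end{coro}

\begin{proof}
The braid is the one associated in~\cite[Proposition~2]{D} with a rectangular
diagram having $O(1)$ edges per letter and per strand. By
\cite[Section~3.3]{D}, an elementary move other than a stabilization changes
this braid by conjugations and at most one exchange move or destabilization,
the latter only if the move is itself a destabilization. Split, composite, and
trivial diagrams give conjugates of braids of the same kinds. Apply
Propositions~\ref{comp}--\ref{triv}.
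\end{proof}

\end{document}
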